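# The full likelihood of a Brown–Resnick field: asymptotic normality and efficiency from a single realization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop the theory of the full likelihood of a Brown–Resnick max-stable field when the number of sites grows. For a single realization on an expanding lattice window, in any spatial dimension, the Fisher information per site converges to a positive definite limit. The model is locally asymptotically normal at every interior parameter, and the global maximum likelihood estimator is asymptotically normal and efficient. Wilks and Bernstein–von Mises theorems hold, and composite likelihoods with blocks of bounded size capture an arbitrarily large fraction of the information. For irregular sites we obtain the optimal rate with any number of replicates, and efficiency when that number diverges, however slowly. The main tool is an exact identity for max-stable scores, which avoids any analysis of the sum over partitions in the density.

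## 1. Introduction

### 1.1 Previous results

The density of a max-stable vector at $k$ sites is a sum over all partitions of the sites. Dombry, Engelke and Oesting [9] proved that a sequence of local likelihood maximizers is asymptotically normal when $k$ is fixed and the number $n$ of independent replicates diverges. They assume known margins and nonsingular Fisher information. The likelihood results in [1] and the Bayesian results in [10, 18] also keep $k$ fixed.

In spatial applications, $k$ is often much larger than $n$. For growing $k$, limit theorems are known for pairwise likelihood [3, 8], extremogram estimators [2], Whittle estimators [7], and low-order composite likelihoods under infill sampling [5]. The efficiency lost by composite likelihoods has been studied by simulation [4] and through Gaussian analogues [13].

To my knowledge, no limit theory for the full likelihood with growing $k$ was available, nor an efficiency bound against which to measure these estimators. Markov methods do not apply, because conditional independence forces independence for max-stable laws with positive continuous densities [19]. This paper supplies that theory for Brown–Resnick fields.

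### 1.2 Setting

Let $W$ be a centered Gaussian field on $\mathbb R^d$ with $\operatorname{Var}(W(y)-W(z))=2\gamma_\eta(y-z)$. Put
$$W^y(z)=W(z)-W(y)-\gamma_\eta(z-y).$$
Let $W_i$ be independent copies of $W$, and let $\{U_i\}$ be an independent Poisson process with intensity $e^{-u}du$. The Brown–Resnick field [15] is the stationary field
$$X_z=\mu+\sigma\max_i\{U_i+W_i^0(z)\}.$$
Its margins are Gumbel. Equivalently, $e^X$ has Fréchet margins with unknown scale and tail index. The parameter $\theta=(\mu,\sigma,\eta)$ ranges over a compact convex set $\Theta\subset\mathbb R^N$ with nonempty interior, on which $\sigma>0$.

A *site set* is a finite set $A\subset\mathbb R^d$ of $k\ge2$ points at mutual distances at least $1$. We assume the following, uniformly on a neighborhood of $\Theta$.

- **(V1)** For $|t|\ge1$, the map $\eta\mapsto\gamma_\eta(t)$ is $C^3$, and its derivatives of orders $0$ to $3$ are bounded by $C|t|^C$.
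- **(V2)** $\gamma_\eta(t)/\log|t|\to\infty$ as $|t|\to\infty$.
- **(V3)** There is $c>0$ such that $\operatorname{Var}\sum_{y\in A}a_yW(y)\ge c\sum a_y^2$ for every site set $A$, whenever $\sum a_y=0$.

Fix $r_0,c_0>0$. A *design* is a site set satisfying the identifiability condition
$$\sum_{y,z\in A,\ |y-z|\le r_0}\{\gamma_\eta(y-z)-\gamma_{\eta'}(y-z)\}^2\ge c_0k|\eta-\eta'|^2\qquad(\theta,\theta'\in\Theta).\tag{I}$$
A *lattice window* is a set $A_L=L\mathcal O\cap\mathbb Z^d$, where $\mathcal O$ is bounded, has positive volume and has a Lebesgue-null boundary. Lattice windows are assumed to satisfy (I) for large $L$.

**Example.** These assumptions hold for the standard family $\gamma(t)=(t^\top\Omega t)^{\alpha/2}$, with $\Omega$ positive definite and $0<\alpha<2$.

Conditions (V1) and (V2) are clear. For (V3), take a smooth $\psi$ with $\|\psi\|_2=1$, supported in the ball of radius $1/2$. The spectral density of the increments is at least $c|\omega|^{-d-\alpha}\ge c'|\hat\psi(\omega)|^2$. By Plancherel's theorem,
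$$\operatorname{Var}\sum a_yW(y)\ge c''\Big\|\sum a_y\psi(\cdot-y)\Big\|_2^2=c''\sum a_y^2 .$$
Lattice windows satisfy (I), because $(\Omega,\alpha)$ is a smooth function of the values $\gamma(e_i)$ and $\gamma(e_i+e_j)$, $i\le j$. In the isotropic case, (I) holds for any site set having at least $ck$ pairs at distances in each of two fixed disjoint compact intervals.

### 1.3 Results

Write $p_{\theta,A}$ for the density of $X_A$, $S_{\theta,A}=\nabla_\theta\log p_{\theta,A}$ for the score, and $I_A(\theta)$ for the Fisher information. We observe $n\ge1$ independent copies $X^{(i)}$ of $X_A$. Let $\hat\theta$ be any measurable global maximizer of the likelihood over $\Theta$.

**Theorem A (bounds for all $n$ and $k$).** For every design, $n\ge1$, $\theta,\theta'\in\Theta$, $q\ge1$ and $\varepsilon>0$:

1. $ck\,\mathrm{Id}\preceq I_A(\theta)\preceq Ck\,\mathrm{Id}$;
2. $\|I_A(\theta)-I_A(\theta')\|\le C_\varepsilon k^{1+\varepsilon}|\theta-\theta'|$;
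3. $E_\theta|\hat\theta-\theta|^q\le C_q(nk)^{-q/2}$.

The constants do not depend on $A$, $n$, $\theta$ or $\theta'$.

For $m\ge2$, let $\Gamma_m=\{1,\dots,m\}^d$ and $\ell=\lceil\sqrt m\rceil$. Let $B_1,B_2,\dots$ be the translates of $\Gamma_m$ by $(m+\ell)\mathbb Z^d$ that lie in $A_L$. Then $T_{\theta,m}=\sum_iS_{\theta,B_i}$ is the score of a block composite likelihood. For fixed $m$, its computational cost is linear in $k$.

**Theorem B (information per site).** For lattice windows and every $\theta\in\Theta$, the limit
$$\mathcal I(\theta)=\lim_{L\to\infty}I_{A_L}(\theta)/|A_L|$$
exists, is positive definite, and does not depend on $\mathcal O$. Moreover,
$$\lim_{m\to\infty}\limsup_{L\to\infty}\frac1{|A_L|}E_\theta|S_{\theta,A_L}-T_{\theta,m}|^2=0 .$$

It follows that the sensitivity $E[TS^\top]$ and the variability $E[TT^\top]$ of the block likelihood, taken per site, both tend to $\mathcal I(\theta)$ in this iterated limit. So does its Godambe information.

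Fix the true parameter $\theta_0$ and define
$$\theta_h=\theta_0+\frac h{\sqrt{nk}},\qquad Z(h)=\prod_{i=1}^n\frac{p_{\theta_h,A}}{p_{\theta_0,A}}(X^{(i)}),\qquad\Delta_h=\nabla\log Z(h),\qquad\mathcal J=\frac{I_A(\theta_0)}k .$$
We write $P_h,E_h$ for probability and expectation under $\theta_h$.

**Theorem C (main theorem).** Let $\theta_0$ be any interior point of $\Theta$. Consider either of the following regimes:

- **(a)** $A=A_L$ with $L\to\infty$, and $n=n_L\ge1$ is arbitrary. In particular, $n=1$ is allowed.
- **(b)** $n\to\infty$, and $A$ runs through an arbitrary sequence of designs, with no restriction on $k$.

Then the following hold under $\theta_0$.

1. *Local asymptotic normality.* We have $\mathcal J^{-1/2}\Delta_0\Rightarrow\mathcal N(0,\mathrm{Id})$ and, uniformly for bounded $h$,
$$\log Z(h)=h^\top\Delta_0-\tfrac12h^\top\mathcal Jh+o_P(1).$$
2. *Efficiency.* We have $\sqrt{nk}(\hat\theta-\theta_0)=\mathcal J^{-1}\Delta_0+o_P(1)$, so $\hat\theta$ is efficient in the Hájek–Le Cam sense, and
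$$\{nI_A(\theta_0)\}^{1/2}(\hat\theta-\theta_0)\Rightarrow\mathcal N(0,\mathrm{Id})$$
with convergence of all moments. The same limit holds with $I_A(\hat\theta)$ in place of $I_A(\theta_0)$.
3. *Wilks.* $2\log\sup_hZ(h)\Rightarrow\chi^2_N$.
4. *Bernstein–von Mises.* Suppose the prior density is bounded, and is continuous and positive at $\theta_0$. Then the total variation distance between the posterior and $\mathcal N(\hat\theta,\{nI_A(\theta_0)\}^{-1})$ tends to zero in probability.

If $\mu$ and $\sigma$ are known, the theorems hold for $\eta$ alone, since Sections 5–7 apply verbatim to that slice of $\Theta$. We do not treat three-parameter GEV margins, infill sampling, or data that are only approximately max-stable. For irregular sites with bounded $n$, we obtain the rate but not the limit law.

### 1.4 The idea

Mixing and moment bounds alone cannot give Theorem C. To see this, let $\epsilon_y,\zeta_y$ be independent signs with mean $\theta$, and observe $(\epsilon_y\epsilon_{y+1},\zeta_y)$ for $1\le y\le k$. This process is stationary and $1$-dependent, with information of order $k$. The data determine $\epsilon$ only up to a global sign. At $\theta_0=0$, the likelihood ratio therefore converges to $\cosh(hG_1)e^{hG_2-h^2}$, with $G_1,G_2$ independent standard normal. Local asymptotic normality fails.

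Max-stability rules out this behavior. Adding independent Poisson points destroys information at a rate given by an energy of the score. But multiplying the Poisson intensity by a constant merely translates $X$. Comparing the two descriptions shows that the score $S$ of any variogram parameter satisfies
$$E\int\{S(X\vee\phi)-S(X)\}^2\,\Lambda(d\phi)=2\,E\,S(X)^2,\tag{1}$$
where $\Lambda$ is the exponent measure. The constant $2$ does not depend on the number of sites.

A general form of (1) bounds the score and shows that the information per site is almost constant on the scale $k^{-1/2}$. Superadditivity of information then forces the score to be close to a sum of local terms, throughout a neighborhood of that size.

Several ingredients are borrowed. These are the Mecke and perturbation formulas for Poisson processes [16], Gaussian interpolation, and the method of Ibragimov and Has'minskii [14]. Superposition followed by rescaling also underlies the max-stable Ornstein–Uhlenbeck semigroup of [6]. The variance comparison in Section 6 is in the spirit of Newman's central limit theorem [17].

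## 2. Preliminaries

Except in Section 2.2, constants are independent of $A$, $n$ and $\theta$. We write $\partial_y=\partial/\partial\phi_y$ for a site $y$, and $\partial^\beta$ for derivatives in $\theta$. We often omit the indices $\theta$ and $A$.

### 2.1 The exponent measure

The vector $X_A$ is the coordinatewise maximum of a Poisson process $\Pi$ on $\mathbb R^A$. By Gaussian exponential tilting [15], its intensity $\Lambda$ has, for each $y\in A$, the representation *rooted at $y$*:
$$\int F\,d\Lambda=\int_{\mathbb R}E\,F(s\mathbf 1+\sigma W^y)\,\sigma^{-1}e^{-(s-\mu)/\sigma}\,ds.\tag{2}$$

Let $Q$ be the precision matrix of the increments of $W$ on $A$, defined by
$$g^\top Qg=\sup_{\sum a_z=0}\{2a^\top g-\operatorname{Var}(a^\top W)\}.$$
Its kernel is $\mathbb R\mathbf 1$, and $\operatorname{Cov}(QW)=Q$. Condition (V3) gives $\|Q\|\le C$. By (2), $\Lambda$ has density
$$\lambda(\phi)\propto\exp\{-\phi_y/\sigma-\tfrac12g^\top Qg\},\qquad g_z=\phi_z/\sigma+\gamma(z-y).$$
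Put $\xi_y=\partial_y\log\lambda$. This function is affine, and
$$|\partial_z\xi_y|\le C,\qquad \xi_y(s\mathbf 1+\sigma W^y)=-\{1+(QW)_y\}/\sigma.\tag{3}$$
The last expression is Gaussian, with bounded mean and variance.

Parameter derivatives of $\lambda$ can be written as derivatives in $\phi$:
$$\begin{aligned}
\partial_\mu\lambda&=\lambda/\sigma=-\sum_y\partial_y\lambda,\qquad
\partial_\sigma\lambda=-\sigma^{-1}\sum_y\partial_y\{(\phi_y-\mu)\lambda\},\\
\partial_{\eta_i}\lambda&=-\frac{\sigma^2}2\sum_{y,z}\partial_{\eta_i}\gamma(y-z)\,\partial_y\partial_z\lambda .
\end{aligned}\tag{4}$$
The first line follows from (2) and the location–scale structure.

For the second line, take $\mu=0$, $\sigma=1$ and a root $o$. Write $\gamma_{yz}=\gamma(y-z)$, and use a dot for $\partial_{\eta_i}$. The vector $W^o$ has means $-\gamma_{zo}$ and covariances $\gamma_{yo}+\gamma_{zo}-\gamma_{yz}$. For $F\in C_c^\infty$, Gaussian interpolation gives
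$$\partial_{\eta_i}\int F\,d\Lambda=\int\Big[-\sum_z\dot\gamma_{zo}\partial_zF+\sum_{y,z}\big(\dot\gamma_{zo}-\tfrac12\dot\gamma_{yz}\big)\partial_y\partial_zF\Big]d\Lambda .$$
The terms containing $\dot\gamma_{zo}$ cancel, because $\sum_y\partial_y\lambda=-\lambda$. Integration by parts and rescaling give (4).

### 2.2 Regularity for a fixed site set

In this subsection constants may depend on $A$. Call a measurable function $G$ on $\mathbb R^A$ *tame* if
$$|G(x)|\le C(1+|x|)^C(1+e^{-C\min x})$$
for some $C$. Sums and products of tame functions are tame.

**Lemma 1.** The density $p_\theta$ is positive and $C^3$ in $\theta$. For $|\beta|\le3$, the functions $\partial^\beta p_\theta/p_\theta$ are tame, uniformly in $\theta$. Every tame function is integrable against $\sup_\theta p_\theta$. For every $s\ge0$, the function
$$x\mapsto\int_{\phi\not\le x}(1+|\phi|)^s\sup_\theta\lambda_\theta(\phi)\,d\phi$$
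is tame.

*Proof.* Put $\operatorname{osc}\phi=\max\phi-\min\phi$. The formula for $\lambda$, rooted at a largest coordinate, gives
$$ce^{-C|\phi|^2}\le\lambda(\phi)\le Ce^{-\max\phi/\sigma-c(\operatorname{osc}\phi)^2},\qquad|\partial^\beta\lambda|\le C(1+|\phi|)^6\lambda.\tag{5}$$
Since $\phi\not\le x$ implies $\max\phi>\min x$, the last assertion follows. In particular, the $\theta$-derivatives of $V(x)=\Lambda\{\phi\not\le x\}$ are tame.

By [9, Proposition 2.1],
$$p(x)=e^{-V(x)}\sum_\tau\prod_{B\in\tau}w_B(x),\qquad w_B(x)=\int_{\phi_{A\setminus B}<x_{A\setminus B}}\lambda(x_B,\phi_{A\setminus B})\,d\phi_{A\setminus B},$$
where $\tau$ ranges over the partitions of $A$. Integrating over the unit cube below $x_{A\setminus B}$ gives $w_B(x)\ge ce^{-C|x|^2}$.

In the integral for $\partial^\beta w_B$, we have $\max\phi\ge-|x|$ and $|\phi|\le C(|x|+\operatorname{osc}\phi)$. By (5), for a large constant $R$, the region $\operatorname{osc}\phi>R(1+|x|)$ contributes at most $w_B(x)$. The remaining region contributes at most $C(1+|x|)^6w_B(x)$. Hence $\partial^\beta p/p$ is tame.

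Finally, $V(x)\ge ce^{-\min x/\sigma}$ and $w_B(x)\le Ce^{-\max_Bx/\sigma}$. One block of each partition contains the largest coordinate of $x$. Therefore
$$p(x)\le Ce^{-\max x/\sigma}\exp(-ce^{-\min x/\sigma})\le C\exp(-c|x|-ce^{-c\min x}).\qquad\square$$

Lemma 1 and (5) justify all differentiations under integral signs below.

### 2.3 Spatial decoupling

**Lemma 2.**

(i) Let $B,B'\subset A$ be at distance $r>0$. For every $s>0$,
$$|\operatorname{Cov}(F(X_B),G(X_{B'}))|\le C_s(|B|+|B'|)^{1/2}r^{-s}\|F\|_4\|G\|_4 .$$

(ii) Let $g$ be the vector of all indicators $1\{X_y\le0\}$, $1\{X_y\le1\}$ and $1\{X_y\vee X_z\le0\}$, for $y,z\in A$ with $0<|y-z|\le r_0$. For every unit vector $a$ and $q\ge2$,
$$\|a^\top(g-Eg)\|_q\le C_q .$$

*Proof.* (See [11] for related mixing bounds.) Let $\Pi_z$ consist of the points of $\Pi$ whose largest coordinate is at $z$. These processes are independent. By (2), the point attaining $X_y$ has increments distributed as $\sigma W^y$. The probability that this point belongs to $\Pi_z$ is therefore at most
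$$P(W^y(z)\ge0)\le Ee^{W^y(z)/2}=e^{-\gamma(y-z)/4}.\tag{6}$$

(i) Recompute $X_B$ using only the $\Pi_z$ with $z$ within distance $r/3$ of $B$, and do the same for $B'$. The two recomputed vectors are independent. By (6), (V2) and the separation of the sites, they differ from the originals with probability at most $C_s(|B|+|B'|)r^{-2s}$. A constant multiple of this bounds the strong mixing coefficient $\alpha$ between $X_B$ and $X_{B'}$. Now apply Davydov's inequality $|\operatorname{Cov}(F,G)|\le8\alpha^{1/2}\|F\|_4\|G\|_4$.

(ii) Let $g^{(z)}$ be obtained by resampling $\Pi_z$. Resampling changes $X_y$ with probability at most $2e^{-\gamma(y-z)/4}$. Hence the matrix $\rho_{iz}=\|g_i-g_i^{(z)}\|_q$ has bounded row and column sums, and thus bounded operator norm. Burkholder's inequality for the martingale that reveals the $\Pi_z$ one at a time gives
$$\|a^\top(g-Eg)\|_q^2\le C_q\sum_z\Big(\sum_i|a_i|\rho_{iz}\Big)^2\le C_q.\qquad\square$$

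## 3. Localizing derivatives of the exponent measure

For a function $G$ on $\mathbb R^A$, write
$$G^+(x,\phi)=G(x\vee\phi),\qquad DG=G^+-G.$$
The natural weight $\partial^\beta\lambda/\lambda$ involves all $k$ sites. When integrated against $DG$, it can be replaced by a weight that sums only over the sites where $\phi$ nearly exceeds $x$.

Put $M(x)=\sum_{y\in A}(1+e^{-2x_y/\sigma})$. The variables $e^{-(X_y-\mu)/\sigma}$ are standard exponential, so
$$\|M(X)\|_q\le C_qk.\tag{7}$$
Also, $V(x)\le\sum_ye^{-(x_y-\mu)/\sigma}\le CM(x)$.

**Lemma 3.** For $1\le|\beta|\le3$ there is a function $u_\beta(x,\phi)$ such that, for every $x$, every tame $G$ and every $q\ge1$,
$$\int DG\;\partial^\beta\lambda\,d\phi=\int DG\;u_\beta\,\lambda\,d\phi,\qquad\int|u_\beta|^q\lambda\,d\phi\le C_qM(x).\tag{8}$$

*Proof.* **Step 1: a divergence form.** For a tuple $\mathbf y=(y_1,\dots,y_r)\in A^r$, put $\partial_{\mathbf y}=\partial_{y_1}\cdots\partial_{y_r}$. We claim that
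$$\partial^\beta\lambda=\sum_{r=1}^6\sum_{\mathbf y\in A^r}\partial_{\mathbf y}(c_{\mathbf y}\lambda).\tag{9}$$
Here $c_{\mathbf y}$ is a polynomial of degree at most $3$ in $\phi_{y_1},\dots,\phi_{y_r}$, with coefficients bounded by $C(1+\operatorname{diam}\mathbf y)^C$.

To obtain (9), iterate (4) and move coefficients inside derivatives using $c\,\partial_zF=\partial_z(cF)-(\partial_zc)F$. The correction term vanishes unless $z$ already belongs to the tuple. Each tuple therefore receives a bounded number of contributions, and (V1) bounds each of them.

**Step 2: cutting off.** Fix a smooth $\chi:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. Define
$$\chi_{\mathbf y}=\prod_j\chi(\phi_{y_j}-x_{y_j}),\qquad u_\beta=\lambda^{-1}\sum_{r,\mathbf y}\partial_{\mathbf y}(c_{\mathbf y}\chi_{\mathbf y}\lambda).$$
Expand $1-\chi_{\mathbf y}$ as a telescoping sum, each term of which contains a factor $1-\chi(\phi_{y_j}-x_{y_j})$. Then $\partial^\beta\lambda-u_\beta\lambda$ is a finite sum of terms $\partial_y\Psi$, where $\Psi$ vanishes for $\phi_y\ge x_y$. Both $\Psi$ and $\partial_y\Psi$ are bounded by a polynomial times $\lambda$.

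On $\{\phi_y\le x_y\}$, the function $DG$ does not depend on $\phi_y$. By (5), $\Psi\to0$ as $\phi_y\to-\infty$ with the other coordinates fixed. Integrating first in $\phi_y$ gives $\int DG\,\partial_y\Psi\,d\phi=0$. Fubini's theorem applies by Lemma 1, since $DG=0$ on $\{\phi\le x\}$. This proves the identity in (8).

**Step 3: moments.** Only tuples contained in $B=\{y:\phi_y>x_y-1\}$ contribute to $u_\beta$. By separation, $|B|\le C(1+\operatorname{diam}B)^d$. The Leibniz rule and (3) give
$$|u_\beta|\le C(1+\operatorname{diam}B)^C\max_{y\in B}(1+|\phi_y|+|\xi_y|)^9 .$$
Every $y\in B$ is at distance at least $\frac12\operatorname{diam}B$ from some $z\in B$. Therefore
$$|u_\beta|^q\le C_q\sum_{y,z\in A}(1+|y-z|)^{Cq}\,1\{y,z\in B\}\,(1+|\phi_y|+|\xi_y|)^{9q}.\tag{10}$$

Integrate the $(y,z)$ term using (2), rooted at $y$. Put $t=\min(x_y,x_z)-1$ and $w=\max(-W^y(z),0)$. The event $\{y,z\in B\}$ implies $s>t+\sigma w$. For every real $a$,
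$$\int_a^\infty(1+|s|)^{9q}e^{-s/\sigma}ds\le C_q(e^{-a/(2\sigma)}+e^{-2a/\sigma}).$$
At $a=t+\sigma w$, this is at most $C_q(1+e^{-2t/\sigma})e^{-w/2}$.

Next, $e^{-w}\le e^{W^y(z)/2}$. By Cauchy–Schwarz, (3) and (6),
$$E\big[e^{-w/2}(1+|\xi_y|)^{9q}\big]\le C_qe^{-\gamma(y-z)/8}.$$
So the $(y,z)$ term of (10) has integral at most
$$C_q(1+|y-z|)^{Cq}e^{-\gamma(y-z)/8}\big(1+e^{-2x_y/\sigma}+e^{-2x_z/\sigma}\big).$$
Summing with (V2) gives $C_qM(x)$. $\square$

## 4. The score identity

Define a finite measure on pairs $(x,\phi)$ by
$$\nu(dx,d\phi)=1\{\phi\not\le x\}\,p(x)\lambda(\phi)\,dx\,d\phi,$$
and put $\bar u=1+\sum_\beta|u_\beta|$. For a nonnegative function $F$ of $x$,
$$\nu(F^+)\le k\,EF,\qquad\nu(F\bar u^q)\le C_qE[FM].\tag{11}$$
The second bound follows from (8) and $V\le CM$. For the first, the Mecke formula [16, Theorem 4.1] gives
$$\nu(F^+)=E\big[F(X)\,\#\{\phi\in\Pi:\phi\not\le\max(\Pi\setminus\{\phi\})\}\big],$$
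and at most $k$ points are counted.

Let $v,b$ be unit vectors in parameter space, with directional derivatives $\partial_v,\partial_b$. Put
$$K_j=\partial_v^jp/p,$$
so that $K_0=1$ and $K_1=v^\top S$. Let $u_{i,b}$ be the linear combination of the $u_\beta$ that corresponds to $\partial_v^i\partial_b\lambda$. Then $|u_{i,b}|\le C\bar u$. For a polynomial $f$, put
$$\mathcal B_f(s,t)=f(s)-f(t)-f'(t)(s-t).$$

**Proposition 4.** For tame $G$ and $j=0,1,2$,
$$\int G\,\partial_v^j\partial_bp\,dx=\sum_{i=0}^j\binom ji\nu(DG\;K_{j-i}\,u_{i,b}).\tag{12}$$
For $j=1,2$,
$$\partial_b\big[Ef(K_j)\big]=-\nu\big(\mathcal B_f(K_j,K_j^+)\,u_{0,b}\big)+\sum_{i=1}^j\binom ji\nu\big(D[f'(K_j)]\,K_{j-i}\,u_{i,b}\big).\tag{13}$$
If $b$ is the direction of $\mu$, then
$$\nu\big(\mathcal B_f(K_j,K_j^+)\big)=\sigma\sum_{i=1}^j\binom ji\nu\big(D[f'(K_j)]\,K_{j-i}\,u_{i,b}\big).\tag{14}$$

*Proof.* We start from the Poisson perturbation formula
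$$\int G\,\partial_bp\,dx=\iint DG\;p(x)\,\partial_b\lambda(\phi)\,d\phi\,dx .$$
To verify it, note that each side integrates $G$ against a finite signed measure. For $G=1\{\cdot\le t\}$ we have $DG=-1\{x\le t,\ \phi\not\le t\}$, so both sides equal $-e^{-V(t)}\partial_bV(t)$. The two measures therefore coincide, and Lemma 1 extends the formula to tame $G$. Applying $\partial_v^j$ and then (8) gives (12).

Write $K=K_j$. Direct differentiation gives
$$\partial_b\int f(K)p=\int\{f(K)-Kf'(K)\}\,\partial_bp+\int f'(K)\,\partial_v^j\partial_bp .$$
Apply (12) to both integrals, with the test functions frozen at the current parameter. The coefficient of $u_{0,b}$ is
$$D[f(K)-Kf'(K)]+K\,D[f'(K)]=-\mathcal B_f(K,K^+).$$
This proves (13).

Now let $b$ be the direction of $\mu$. Since $\partial_\mu\lambda=\lambda/\sigma$, the preceding calculation is valid with $u_{0,b}=1/\sigma$. Also, $p$ and $K_j$ depend on $(x,\mu)$ only through $x-\mu\mathbf 1$. So the law of $K_j$ does not depend on $\mu$, and the left side of (13) vanishes. This gives (14). $\square$

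For a variogram direction $v$, we have $\partial_v\partial_\mu\lambda=\partial_v\lambda/\sigma$. Taking $j=1$ and $f(s)=s^2$ in (14), and using (12), yields (1).

**Proposition 5.** For every site set, $q\ge2$ and $\varepsilon>0$,
$$\|K_1\|_q\le C_q\sqrt k,\qquad\|K_2\|_q\le C_qk,\qquad|\partial_bEK_1^2|\le C_\varepsilon k^{1+\varepsilon}.$$

*Proof.* We treat $j=1$ and then $j=2$. Let $q$ be even, and put
$$K=K_j,\qquad w=|K|+|K^+|,\qquad H=\sum_{i<j}|K_i|.$$
By induction, $\|H\|_s\le C_sk^{(j-1)/2}$ for every $s$. Define
$$\mathcal E=\nu\big((DK)^2w^{q-2}\big),\qquad\mathcal R=\nu\big(w^{q-2}H^2\bar u^2\big).$$
Both are finite by Lemma 1 and (11).

For $f(s)=s^q$, Taylor's formula gives
$$\mathcal B_f(K,K^+)\ge c_q(DK)^2w^{q-2},\qquad|D[K^{q-1}]|\le C_q|DK|\,w^{q-2}.$$
By (14) and Cauchy–Schwarz, $\mathcal E\le C_q\sqrt{\mathcal E\mathcal R}$. Next apply (12) with $G=K^{q-1}$, $b=v$, and $j-1$ in place of $j$. This gives $EK^q\le C_q\sqrt{\mathcal E\mathcal R}$. Consequently,
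$$\mathcal E+EK^q\le C_q\mathcal R.\tag{15}$$

By (7), (11) and Hölder's inequality,
$$\begin{aligned}
\nu(|K|^{q-2}H^2\bar u^2)&\le C\|K\|_q^{q-2}\|H^2M\|_{q/2}\le C_qk^j\|K\|_q^{q-2},\\
\nu(|K^+|^{q-2}H^2\bar u^2)&\le(kEK^q)^{1-2/q}\big(C_qE[H^qM]\big)^{2/q}\le C_qk^j\|K\|_q^{q-2}.
\end{aligned}$$
Thus $\mathcal R\le C_qk^j\|K\|_q^{q-2}$, and (15) gives $\|K\|_q^2\le C_qk^j$. This proves the two moment bounds.

The case $j=1$, $q=2$ of (15) also gives
$$\nu((DK_1)^2)\le Ck.\tag{16}$$
From (11) and the moment bounds, $\nu((DK_1)^4)\le Ck^3$ and $\nu(\bar u^s)\le C_sk$. Equation (13) with $f(s)=s^2$ reads
$$\partial_bEK_1^2=2\nu(DK_1\,u_{1,b})-\nu((DK_1)^2u_{0,b}).$$
The first term is $O(k)$ by (16) and Cauchy–Schwarz. By Hölder's inequality, the second is bounded in absolute value by
$$C\,\nu((DK_1)^2)^{1-1/q}\,\nu((DK_1)^4)^{1/(2q)}\,\nu(\bar u^{2q})^{1/(2q)}\le C_qk^{1+1/q}.$$
Take $q>1/\varepsilon$. $\square$

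## 5. Proof of Theorem A

Proposition 5 gives part 2 and the upper bound in part 1.

**The lower bound on information.** Let $\pi(\theta)=E_\theta g$, with $g$ as in Lemma 2(ii). Its coordinates are
$$\exp(-e^{\mu/\sigma}),\qquad\exp(-e^{(\mu-1)/\sigma}),\qquad\exp\Big\{-2e^{\mu/\sigma}\Phi\Big(\sqrt{\gamma(y-z)/2}\Big)\Big\},$$
where $\Phi$ is the standard normal distribution function. The first two determine $(\mu,\sigma)$ smoothly, and all three determine $\gamma(y-z)$ smoothly. By (V1) and (V3), the relevant values $\gamma(y-z)$ lie in a compact subset of $(0,\infty)$. These inverse maps are therefore Lipschitz. There are $O(k)$ pairs, so (I) gives
$$|\pi(\theta)-\pi(\theta')|\ge c\sqrt k\,|\theta-\theta'|.\tag{17}$$
For interior $\theta$, take $a=\partial_v\pi/|\partial_v\pi|$. Lemma 2(ii) yields
$$c\sqrt k\le|\partial_v\pi|=E[K_1\,a^\top(g-\pi)]\le C(v^\top I_Av)^{1/2}.$$
The bound extends to all of $\Theta$ by continuity.

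**Distant alternatives.** Let $\theta_0\in\Theta$ and $\mathcal U=\sqrt{nk}(\Theta-\theta_0)$. For nonzero $h\in\mathcal U$, let $a$ be the unit vector in the direction of $\pi(\theta_h)-\pi(\theta_0)$. Consider the statistic $n^{-1/2}\sum_ia^\top g(X^{(i)})$.

Its central moments are bounded, by Lemma 2(ii) and the Marcinkiewicz–Zygmund inequality. By (17), its means under $P_0$ and $P_h$ differ by at least $c|h|$. Thresholding at the midpoint gives an event $F$ with
$$P_0(F^c)+P_h(F)\le C_s|h|^{-s}\qquad\text{for every }s.$$
By Cauchy–Schwarz, $E_0Z(h)^{1/2}\le P_0(F^c)^{1/2}+P_h(F)^{1/2}$.

Fix an even $q>N$ and put $Y=Z^{1/q}$. Jensen's inequality, Proposition 5 and the Marcinkiewicz–Zygmund inequality give
$$E_0Y(h)\le C_s|h|^{-s}\ \text{ for every }s,\qquad E_0|\nabla Y(h)|^q=q^{-q}E_h|\Delta_h|^q\le C.\tag{18}$$

**Uniform control.** For $h\in\mathcal U$ and $r\le1$, the set $\mathcal U\cap B(h,r)$ is convex and has volume at least $cr^N$. Morrey's inequality on convex sets ([12, Lemma 7.16] and Hölder's inequality) gives
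$$\operatorname*{osc}_{\mathcal U\cap B(h,r)}Y\le Cr^{1-N/q}\|\nabla Y\|_{L^q(\mathcal U\cap B(h,r))}.\tag{19}$$
Bound each value of $Y$ by its average over such a set plus its oscillation there. For $|h|\ge3$, (18) then gives
$$E_0\sup_{\mathcal U\cap B(h,1)}Y\le C_sr^{-N}|h|^{-s}+Cr^{1-N/q}.$$
Choose $r$ to be a large negative power of $|h|$, and then choose $s$ larger still. The left side thus decays faster than every power of $|h|$.

Cover $\{|h|\ge R\}$ by unit balls centered on a fixed lattice. Let $\Xi_R$ be the sum of the suprema of $Y$ over those balls. For $R\ge4$ and every $s$,
$$E_0\Xi_R\le C_sR^{-s},\qquad\sup_{h\in\mathcal U,\,|h|\ge R}Z(h)\le\Xi_R^q,\qquad\int_{h\in\mathcal U,\,|h|\ge R}Z(h)\,dh\le C\,\Xi_R^q.\tag{20}$$
The maximizer $\hat h=\sqrt{nk}(\hat\theta-\theta_0)$ satisfies $Z(\hat h)\ge1$. Hence
$$P_0(|\hat h|\ge R)\le P_0(\Xi_R\ge1)\le C_sR^{-s}.$$
This proves part 3. $\square$

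## 6. Proof of Theorem B

Fix a unit vector $v$, and write $s_B=v^\top S_{\theta,B}$ and $J_B=E_\theta s_B^2$. For $B\subset A$ we have $s_B=E[s_A\mid X_B]$. In particular, $J_B\le J_A$. For subsets $B_i\subset A$, expanding the square gives
$$0\le E\Big(s_A-\sum_is_{B_i}\Big)^2=J_A-\sum_iJ_{B_i}+\sum_{i\ne j}E[s_{B_i}s_{B_j}].\tag{21}$$

**Lower bound.** Use the blocks that define $T_{\theta,m}$. Their number is $(1+o(1))k/(m+\ell)^d$ as $L\to\infty$. By Lemma 2(i) and Proposition 5, the cross terms in (21) have total absolute value at most $k\varepsilon_m$, uniformly in $\theta$, where
$$\varepsilon_m=C_sm^{3d/2}\sum_{t\in\mathbb Z^d\setminus\{0\}}(\ell|t|_\infty)^{-s}.$$
For a fixed $s>3d$, we have $\varepsilon_m\to0$. By stationarity,
$$\liminf_L\frac{J_{A_L}}{|A_L|}\ge\frac{J_{\Gamma_m}}{(m+\ell)^d}-\varepsilon_m.$$
So the left side is at least $J:=\limsup_mJ_{\Gamma_m}/m^d$, which is finite by Proposition 5. Taking $\mathcal O=(0,1]^d$ shows that $J_{\Gamma_m}/m^d\to J$. By monotonicity, $J_{A_L}/|A_L|\to J$ whenever $\mathcal O$ is an axis-parallel cube.

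**Upper bound.** For general $\mathcal O$, enclose $\overline{\mathcal O}$ in a cube $\mathcal O_0$. Given $\varepsilon>0$, choose finitely many disjoint closed cubes $\mathcal O_i\subset\mathcal O_0\setminus\overline{\mathcal O}$ that fill this set up to volume $\varepsilon$. Apply (21) to the lattice points of $L\mathcal O_0$, with subsets given by $L\mathcal O$ and the $L\mathcal O_i$. These subsets are at mutual distances of order $L$, so the cross terms tend to zero. Therefore
$$\limsup_LJ_{A_L}/L^d\le J(\operatorname{vol}\mathcal O+\varepsilon).$$

It follows that $J_{A_L}/|A_L|\to J$. Polarization gives the matrix limit $\mathcal I(\theta)$, which is positive definite by Theorem A. Finally, (21) gives
$$\limsup_Lk^{-1}E(s_{A_L}-v^\top T_{\theta,m})^2\le J-\frac{J_{\Gamma_m}}{(m+\ell)^d}+\varepsilon_m,\tag{22}$$
and the right side tends to zero as $m\to\infty$. $\square$

The regularity of the information in Theorem A(2) makes this approximation uniform over local alternatives.

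**Lemma 6.** For each $\theta_0$ there are numbers $\delta_m\to0$ such that, for every $R$,
$$\limsup_L\ \sup_{|\theta-\theta_0|\le R/\sqrt k}\ \frac1kE_\theta\big|S_{\theta,A_L}-(T_{\theta_0,m}-E_\theta T_{\theta_0,m})\big|^2\le\delta_m .$$

*Proof.* On this range of $\theta$, Theorem A(2) with $\varepsilon=1/4$ gives, uniformly,
$$I_{A_L}(\theta)/k=I_{A_L}(\theta_0)/k+O(k^{-1/4})=\mathcal I(\theta_0)+o(1).\tag{23}$$
For fixed $m$, the matrix $I_{\Gamma_m}(\theta)$ is continuous in $\theta$. Thus (22) holds uniformly on this range, with its right side evaluated at $\theta_0$. Sum it over the coordinate directions to define $\delta_m$.

It remains to replace $T_{\theta,m}$ by $T_{\theta_0,m}-E_\theta T_{\theta_0,m}$. Their difference is the centered sum of the variables $S_{\theta,B_i}-S_{\theta_0,B_i}$. By Lemma 1 applied to $\Gamma_m$, each of these has $L^4(P_\theta)$ norm at most $C_m|\theta-\theta_0|$. By Lemma 2(i), the centered sum has second moment at most $C_mk|\theta-\theta_0|^2=o(k)$. $\square$

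## 7. Proof of Theorem C

### 7.1 The expansion in regime (a)

Write $\mathcal I=\mathcal I(\theta_0)$. By Lemma 6 and a diagonal argument, we can let $m=m(L)\to\infty$ so slowly that the statistic
$$G=(nk)^{-1/2}\sum_{i=1}^nT_{\theta_0,m}(X^{(i)})$$
satisfies
$$\sup_{|h|\le R}E_h|\Delta_h-(G-E_hG)|^2\to0\qquad\text{for every }R.$$
Here we used that the errors from different replicates are independent and centered.

By (23), the Jacobian of $h\mapsto E_hG$ is
$$\operatorname{Cov}_h(G,\Delta_h)=I_A(\theta_h)/k+o(1)=\mathcal I+o(1),$$
uniformly for bounded $h$. Since $E_0G=0$, we conclude that
$$\sup_{|h|\le R}E_h|\Delta_h-G+\mathcal Ih|^2\to0.\tag{24}$$
In particular, $G-\Delta_0\to0$ in $L^2(P_0)$, and $G$ is bounded in $L^2(P_h)$ for each $h$.

Fix $h$, and put $g=h^\top G$ and $a=h^\top\mathcal Ih$. For $0\le t\le1$, define
$$\psi_t=Z(th)^{1/2}\exp(-tg/2+t^2a/4).$$
Then $\psi_0=1$ and $\psi_t'=\frac12\psi_t(h^\top\Delta_{th}-g+ta)$. For each $\kappa>0$, (24) gives
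$$E_0[(\psi_1-1)^2;\,|g|\le\kappa]\le e^{\kappa+a/2}\int_0^1E_{th}(h^\top\Delta_{th}-g+ta)^2\,dt\to0.\tag{25}$$
Since $g$ is tight and $Z(h)=\psi_1^2e^{g-a/2}$, this proves the expansion in part 1 for fixed $h$.

The same estimate identifies the limit law. Suppose that $G\Rightarrow G_\infty$ under $P_0$ along a subsequence. If $\kappa$ is not an atom of $|h^\top G_\infty|$, then (25) gives
$$E\big[e^{h^\top G_\infty-a/2};\,|h^\top G_\infty|\le\kappa\big]=\lim P_h(|g|\le\kappa)\in[1-C_h\kappa^{-2},\,1].$$
Letting $\kappa\to\infty$ yields $Ee^{h^\top G_\infty}=e^{h^\top\mathcal Ih/2}$ for every $h$. Hence $\Delta_0\Rightarrow\mathcal N(0,\mathcal I)$.

### 7.2 The expansion in regime (b)

We have $\partial_v^2\sqrt p=(\frac12K_2-\frac14K_1^2)\sqrt p$. By Proposition 5, this function has $L^2(dx)$ norm at most $Ck$. For fixed $h$, Taylor's formula with integral remainder gives
$$w_i:=\sqrt{p_{\theta_h}/p_{\theta_0}}\,(X^{(i)})-1=\tfrac12\zeta_i+r_i,\qquad\zeta_i=\frac{h^\top S_{\theta_0}(X^{(i)})}{\sqrt{nk}},$$
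where $E_0r_i^2=O(n^{-2})$ and $E_0\zeta_i^4=O(n^{-2})$.

Put $a=h^\top\mathcal Jh$. These bounds imply
$$nE_0w_1^2=\tfrac a4+o(1),\qquad\sum_iw_i^2=\tfrac a4+o_P(1),\qquad\max_i|w_i|=o_P(1).$$
Since $E_0(1+w_1)^2=1$, we have $2E_0r_1=2E_0w_1=-E_0w_1^2$. Also, $\operatorname{Var}\sum_ir_i=O(1/n)$. Hence $2\sum_iw_i=h^\top\Delta_0-a/4+o_P(1)$, and
$$\log Z(h)=2\sum_i\log(1+w_i)=h^\top\Delta_0-a/2+o_P(1).$$
Lyapunov's theorem and Theorem A(1) give $\mathcal J^{-1/2}\Delta_0\Rightarrow\mathcal N(0,\mathrm{Id})$.

### 7.3 Conclusion in both regimes

Put $Z^*(h)=\exp(h^\top\Delta_0-\frac12h^\top\mathcal Jh)$. By (18) and (19), the processes $Z^{1/q}$ are equicontinuous in probability on bounded sets. The same holds for $(Z^*)^{1/q}$, which is also bounded away from zero in probability on such sets. The pointwise expansion is therefore uniform on bounded sets. This proves part 1.

By Theorem A, $\hat h$ is tight, and the eigenvalues of $\mathcal J$ lie in $[c,C]$. The function $\log Z^*$ is thus uniformly strongly concave, with tight maximizer $\mathcal J^{-1}\Delta_0$. The uniform expansion gives
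$$\hat h=\mathcal J^{-1}\Delta_0+o_P(1),\qquad2\log Z(\hat h)=\Delta_0^\top\mathcal J^{-1}\Delta_0+o_P(1).$$
Moments converge by Theorem A(3). By Theorem A(2),
$$k^{-1}\|I_A(\hat\theta)-I_A(\theta_0)\|=O_P\big(k^{1/4}(nk)^{-1/2}\big)=o_P(1).$$
This proves parts 2 and 3.

Finally, let $\varpi$ be the prior density. The uniform expansion and the tail bound (20) give
$$\int\big|\varpi(\theta_h)Z(h)1_{\mathcal U}(h)-\varpi(\theta_0)Z^*(h)\big|\,dh\to0$$
in probability. Moreover, $\int Z^*\ge c$. After normalization, the posterior of $h$ is within $o_P(1)$ of $\mathcal N(\mathcal J^{-1}\Delta_0,\mathcal J^{-1})$ in total variation. Replacing the mean by $\hat h$ and rescaling proves part 4. $\square$
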